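\documentclass[10pt]{amsart}
\usepackage{amssymb,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{col}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem*{claim}{Claim}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem}{Remark}

\newcommand{\kp}{\kappa}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\Sb}{\mathbb S}
\newcommand{\restr}{\mathord{\restriction}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\pf}{\noindent{\sc Proof:} }
\newcommand{\QED}{\mbox{}\hfill QED\medskip}

\begin{document}

\title{Partition Relations without Weak Compactness, and a Problem of Erd\H os and Hajnal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
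It follows from Jensen's work that in $L$ every strongly inaccessible cardinal $\kp$ which is not weakly compact satisfies $\kp\nrightarrow[\kp]^2_\kp$. Erd\H os and Hajnal asked whether this is a theorem of $ZFC$. We show that not even $\kp\nrightarrow[\kp]^2_3$ follows:

\smallskip
{\bf Theorem} $(GCH)$ Let $\kp$ be weakly compact. There is a generic extension in which $GCH$ holds, $\kp$ is strongly inaccessible but not weakly compact, and every colouring of $[\kp]^2$ with fewer than $\kp$ colours takes at most two values on some set of size $\kp$.
\smallskip

Both the number two and the large cardinal hypothesis are optimal. From stronger hypotheses we treat all finite exponents at once, and obtain a strongly inaccessible Rowbottom cardinal which is not weakly compact.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is Jensen's theorem \cite{Je} that in $L$ a regular uncountable cardinal which is not weakly compact carries both a non-reflecting stationary set and a Suslin tree. In $L$, then, quite weak compactness properties already characterise weak compactness. Bagaria, Magidor and Sakai \cite{BMS} and Brickhill and Welch \cite{BW} carried the characterisation by reflection up the hierarchy of indescribable cardinals, and \cite{BW} also studies the corresponding partition properties. One would like to know which such characterisations survive outside $L$. Those by reflection do not: see Kunen \cite{Ku}, and for stronger forms of reflection \cite{BN}, \cite{BNZ} and \cite{BZ}.

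Here we consider the characterisation by square bracket partition relations. Recall that $\kp\rightarrow[\kp]^2_\lambda$ says that every colouring of the pairs from $\kp$ with $\lambda$ colours omits a colour on some set of size $\kp$. For $\lambda=2$ this is weak compactness, and the relation becomes weaker as $\lambda$ grows. Erd\H os, Hajnal and Rado \cite{EHR} showed that under $GCH$ even $\kp\rightarrow[\kp]^2_\kp$ fails at every successor cardinal. The remaining regular cardinals are the subject of Problem 16 in the list of Erd\H os and Hajnal \cite{EH}:
\begin{center}
\emph{If $\kp$ is strongly inaccessible and not weakly compact, must $\kp\nrightarrow[\kp]^2_\kp$?}
\end{center}

There has been a good deal of evidence for a positive answer. The negative relation follows from a $\kp$-Suslin tree, so the answer is yes in $L$ (see Shore \cite{Sho}). Todor\v cevi\'c \cite{To} derived it from a non-reflecting stationary set, and Rinot \cite{Ri} from $\Box(\kp)$. Kunen's model is no counterexample, since its failure of weak compactness is witnessed by a Suslin tree. In the other direction, Shelah \cite{Sh1} obtained positive square bracket relations at the continuum, where weak compactness fails for reasons of cardinal arithmetic. At a strongly inaccessible cardinal that reason is not available, and there has to be an Aronszajn tree.

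We show that the answer is consistently no. The idea is as follows. In Kunen's model $\kp$ becomes weakly compact again once a branch is added to the tree. So we could build a homogeneous set for a colouring by following a descending sequence of conditions in the branch forcing, at the price of adding a branch. Instead we follow a whole generic \emph{tree} of such conditions, none of whose cofinal branches is ever added. Each new point of the set is supplied by one node of this tree and must be acceptable to all the others. When a node splits, either half may later supply a point which the other has to accept, and this is the source of the two colours.

In more detail: Section 2 defines these forcings with labelled trees and shows that they can be iterated. Each stage of the iteration, followed by the addition of branches, is a closed forcing (Lemma \ref{flat}). This extends the observation on which \cite{Ku} rests. Nevertheless the iteration itself adds no branch to the first tree (Theorem \ref{seal}). In Section 3 we find the labelled tree appropriate to a colouring of pairs, and deduce:

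\begin{thm*}[\ref{main}] $(GCH)$
Let $\kp$ be weakly compact. There is a generic extension in which $GCH$ holds, $\kp$ is inaccessible but not weakly compact, and $\kp\rightarrow[\kp]^2_{\lambda,2}$ for every $\lambda<\kp$. In particular $\kp\rightarrow[\kp]^2_3$ and $\kp\rightarrow[\kp]^2_\kp$.
\end{thm*}

\noindent The bound of two recalls Galvin's theorem on colourings of pairs of rationals. The density argument by which we choose the two colours is akin to one used by Raghavan and Todor\v cevi\'c \cite{RT}.

Section 4 deals with all finite exponents simultaneously:

\begin{thm*}[\ref{allexp}]
There are natural numbers $t_n$, with $t_2=2$, such that the following holds. If $\kp$ is supercompact and there is a measurable cardinal above $\kp$, then in some generic extension $\kp$ is inaccessible but not weakly compact, and for every $\lambda<\kp$ and $c:[\kp]^{<\omega}\rightarrow\lambda$ there is $X\in[\kp]^\kp$ with $|c``[X]^n|\leq t_n$ for all $n\geq 1$. In particular $\kp$ is Rowbottom, and so J\'onsson.
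\end{thm*}

\noindent For this we adapt the method of Harrington's forcing proof of the Halpern--L\"auchli theorem, in the form Shelah gave it for uncountable cardinals (\cite{Sh2}, see also \cite{DLM}).

Section 5 shows that a negative answer to the Erd\H os--Hajnal problem has exactly the consistency strength of a weakly compact cardinal, and relates our models to the reflection properties of \cite{BW}.

\subsection{Preliminaries and Notation}

For background see \cite{Ka} and \cite{Cu}. Inaccessible means strongly inaccessible. Throughout, $\kp$ is inaccessible and \emph{small} means of size less than $\kp$. We write $\kp\rightarrow[\kp]^n_{\lambda,m}$ if for every $c:[\kp]^n\rightarrow\lambda$ there is $X\in[\kp]^\kp$ with $|c``[X]^n|\leq m$. For $Y,A\subseteq\kp$ we write $Y\subseteq^*A$ if $Y\setminus A$ is bounded.

In a forcing, $p\leq q$ means that $p$ is stronger. A forcing is \emph{closed} (\emph{directed closed}) if every small descending sequence (small directed set) has a lower bound. It is \emph{distributive} if every small family of dense open sets has dense intersection.

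We shall use the following known results. The first is immediate from the filter property of weakly compact cardinals.

\begin{fact}\label{unsplit}
Let $\kp$ be weakly compact, $Y_0\subseteq\kp$ unbounded, and $\mathcal A$ a family of at most $\kp$ subsets of $\kp$. There is an unbounded $Y\subseteq Y_0$ such that $Y\subseteq^*A$ or $Y\subseteq^*\kp\setminus A$ for each $A\in\mathcal A$.
\end{fact}

\begin{fact}[Silver, Kunen; see \cite{Ku}, \cite{Cu}]\label{silver}
If $GCH$ holds and $\kp$ is weakly compact, there is a generic extension satisfying $GCH$ in which $\kp$ is inaccessible and $Add(\kp,1)$ forces that $\kp$ is weakly compact. Every atomless closed forcing of size $\kp$ is equivalent to $Add(\kp,1)$.
\end{fact}

\begin{fact}[Laver \cite{La}]\label{laver}
If $\kp$ is supercompact, then after a forcing of size $\kp$ it is supercompact and remains so after any directed closed forcing.
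\end{fact}

\begin{fact}[Rinot \cite{Ri}]\label{rinot}
A regular uncountable cardinal $\mu$ with $\mu\rightarrow[\mu]^2_\mu$ is weakly compact in $L$.
\end{fact}

\section{Iterating Labelled Trees}

\subsection{Definitions and Basic Properties}

We begin with the forcing which adds branches. Its conditions will serve as labels.

\begin{defn}
A \emph{normal tree} is a non-empty $T\subseteq{}^{<\kp}2$, closed under initial segments, in which every node has extensions on all higher levels and has two incomparable extensions. A \emph{forest} is a disjoint union of normal trees.

Given a forest $F$ and a set $J$, let $\R(J)$ consist of the small partial functions from $J$ to $F$. We put $r'\leq r$ if $\dom r'\supseteq\dom r$ and $r'(j)$ extends $r(j)$ for all $j\in\dom r$.
\end{defn}

If $F\neq\emptyset$, a generic for $\R(J)$ is a family $\la g_j:j\in J\ra$, each $g_j$ being a cofinal branch of one of the trees.

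In Section 3 only single nodes will need labels, but in Section 4 we must also label finite sequences of nodes, so we allow this from the start. A \emph{$k$-tuple} from a set $\Phi$ will always mean an \emph{injective} map $t:k\rightarrow\Phi$, where $k<\omega$. Let $\Phi^*$ be the set of non-empty tuples from $\Phi$, and put
$$\R[\Phi]=\R(\Phi^*\times\kp).$$
For $p\in\R[\Phi]$ and a $k$-tuple $t$ from $\Phi$, define $p^t\in\R[k]$ by $p^t(\sigma,z)=p(t\circ\sigma,z)$. Note that $\R[0]=\{\emptyset\}$. We identify $\R[1]$ with $\R(\kp)$ and call it $\R$.

Given $\pi:\Phi'\rightarrow\Phi$, we say $p'\in\R[\Phi']$ \emph{refines} $p\in\R[\Phi]$ along $\pi$ if $(p')^t\leq p^{\pi\circ t}$ for every tuple $t$ from $\Phi'$ such that $\pi\circ t$ is injective.

\begin{defn}\label{rule}
Fix a forest $F$.
\begin{enumerate}
\item A \emph{rule} over $F$ is a family $O=\la O_{a,k}:a\in[\kp]^{<\omega},\,k<\omega\ra$ in which each $O_{a,k}$ is an open (that is, downward closed) subset of $\R[k]$. The rule \emph{permits} $a$ if $O_{a,0}\neq\emptyset$.
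\item A \emph{position} is a triple $(X,\Phi,p)$, where $X\subseteq\kp$ and $\Phi$ are small and $p\in\R[\Phi]$. The members of $X$ are its \emph{marks}, and $p$ is its \emph{label}.
\item The position \emph{obeys} $O$ if $p^t\in O_{a,k}$ for all $a\in[X]^{<\omega}$, all $k<\omega$ and all $k$-tuples $t$ from $\Phi$.
\item $O$ is \emph{viable} if some position $(\emptyset,\{u\},p)$ obeys it, and the following hold whenever $(X,\Phi,p)$ obeys it and $u\in\Phi$.

\emph{Splitting:} Let $\Phi'$ result from $\Phi$ by replacing $u$ with two new points $u_0,u_1$. Some $(X,\Phi',p')$ obeys $O$, where $p'$ refines $p$ along the map which sends $u_0,u_1$ to $u$ and fixes the other points.

\emph{Marking:} For arbitrarily large $\beta<\kp$, some $(X\cup\{\beta\},\Phi\setminus\{u\},p')$ obeys $O$, where $p'$ refines $p$ along the inclusion.
\end{enumerate}
\end{defn}

The \emph{trivial rule}, with $O_{a,k}=\R[k]$ throughout, is viable over any forest, including the empty one.

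\begin{defn}
Let $O$ be a viable rule. Apart from a formal weakest element, a condition in $\Sb(O)$ is a sequence $s=\la(X_\beta,\Phi_\beta,p_\beta):\beta\leq\gamma\ra$ of positions obeying $O$, with $\gamma<\kp$ and $\emptyset\neq\Phi_\beta\subseteq{}^\beta2$, such that for $\beta<\beta'\leq\gamma$:
\begin{enumerate}
\item restriction to $\beta$ maps $\Phi_{\beta'}$ onto $\Phi_\beta$;
\item $p_{\beta'}$ refines $p_\beta$ along this map;
\item $X_\beta\subseteq X_{\beta'}$.
\end{enumerate}
The order is end-extension. We call $\bigcup_\beta\Phi_\beta$ the \emph{tree} of $s$, the members of $\Phi_\gamma$ its \emph{top nodes}, and $p_\gamma$ its \emph{top label}.
\end{defn}

\begin{prop}\label{step}
A condition with top label $p$ can be extended by one level in each of the following ways.
\begin{enumerate}
\item Each top node gets exactly one successor, chosen as we please, and the new label is a copy of any given $p'\leq p$.
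\item A given top node gets two successors.
\item A mark above a given bound is added.
\end{enumerate}
\end{prop}

\pf (1) holds because the sets $O_{a,k}$ are open, and (2) is splitting. For (3), split a top node $u$ into $u_0,u_1$, apply marking to $u_1$, and use the resulting position as the new level. \QED

For the rest of this section fix an iteration $\la\Q_\eta,\dot\Sb_\zeta:\eta\leq\kp^+,\zeta<\kp^+\ra$ with small supports, of the following kind. Let $T_\zeta$ be the union of the trees of the generic conditions at stage $\zeta$, and let $F_\eta$ be the disjoint union of the $T_\zeta$ for $\zeta<\eta$. Then $\Q_\zeta$ is to force that $\dot\Sb_\zeta=\Sb(\dot O_\zeta)$ for a viable rule $\dot O_\zeta$ over $F_\zeta$. We call this an \emph{iteration of rules}. That $F_\zeta$ is a forest is verified inductively in Lemma \ref{flat}. Nodes are always understood to be tagged with the index of their tree.

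\subsection{Flat Conditions}

\begin{defn}
A condition $q\in\Q_\eta$ is \emph{flat} if for each $\zeta$ in its support:
\begin{enumerate}
\item $q(\zeta)$ is the canonical name of a non-trivial condition lying in $V$, with which we identify it;
\item every value of the top label of $q(\zeta)$ is a top node of some $q(\xi)$.
\end{enumerate}
For $|J|\geq\kp$, let $\D_\eta(J)$ be the set of pairs $(q,r)$ where $q\in\Q_\eta$ is flat and $r$ is a small partial function on $J$ whose range is the set of all top nodes of all the $q(\zeta)$. It is ordered coordinatewise, the order on $r$ being that of $\R(J)$.
\end{defn}

We need to describe the lower bounds of a small directed set $C$ of flat conditions. For each $\zeta$ in the union of their supports, the conditions $q(\zeta)$ for $q\in C$ form a chain under end-extension. Let $\tau_\zeta$ be the union of their trees. Call $\zeta$ \emph{growing} if $\tau_\zeta$ has no top level. We identify a cofinal branch of such a $\tau_\zeta$ with its union.

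Let $\zeta$ be growing, let $b$ be a non-empty tuple of cofinal branches of $\tau_\zeta$, and let $z<\kp$. Consider the nodes $p_\beta(b\restr\beta,z)$, for those $\beta$ where this is defined, the $p_\beta$ being the labels at coordinate $\zeta$. They form a chain. Suppose it is non-empty. By flatness and directedness it lies in $\tau_\xi$ for some $\xi<\zeta$, and it contains a top node of $q(\xi)$ for all sufficiently strong $q\in C$. We denote its union by $b\cdot z$. This is a cofinal branch of $\tau_\xi$ if $\xi$ is growing, and a top node of $\tau_\xi$ otherwise.

\begin{lem}\label{limit}
In this situation, suppose that for each growing $\zeta$ we have a set $B_\zeta$ of cofinal branches of $\tau_\zeta$ such that:
\begin{enumerate}
\item every node of $\tau_\zeta$ lies on a member of $B_\zeta$;
\item if $b$ is a tuple from $B_\zeta$ and $b\cdot z$ is a branch of a growing $\tau_\xi$, then $b\cdot z\in B_\xi$.
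\end{enumerate}
Then $C$ has a flat lower bound $q^*$ whose top level at each growing $\zeta$ is $B_\zeta$.
\end{lem}

\pf If $\zeta$ is not growing, let $q^*(\zeta)$ be the longest $q(\zeta)$. If $\zeta$ is growing, take the union of the $q(\zeta)$ and add a last position $(X,B_\zeta,p)$. Here $X$ is the set of all earlier marks, and $p(b,z)=b\cdot z$ whenever this is defined. All of these objects are small, as $\kp$ is inaccessible.

We check by induction on $\zeta$ that $q^*\restr\zeta$ is a condition below each $q\restr\zeta$. Only the step at a growing $\zeta$ needs comment. By (2) the values of $p$ are top nodes of $q^*\restr\zeta$, so that condition forces $p\in\R[B_\zeta]$. By construction $p$ refines the earlier labels, and by (1) the restriction maps are onto. Given $a\in[X]^{<\omega}$ and a $k$-tuple $b$ from $B_\zeta$, there is an earlier level $\beta$ such that $a\subseteq X_\beta$ and $b\restr\beta$ is injective. It is forced that $p_\beta^{b\restr\beta}\in O_{a,k}$, and hence that $p^b\in O_{a,k}$. So the new position obeys the rule.

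For flatness it remains to consider a non-growing $\zeta$. The values of its top label are top nodes of all sufficiently strong members of $C$, and therefore of $q^*$. \QED

\begin{lem}\label{flat}
Let $\eta\leq\kp^+$ and $|J|\geq\kp$.
\begin{enumerate}
\item $\D_\eta(J)$ is directed closed.
\item $\Q_\eta$ is distributive and forces that $T_\zeta$ is normal for each $\zeta<\eta$.
\item $\D_\eta(J)$ is dense in $\Q_\eta*\dot\R(J)$, where $\R(J)$ is formed from $F_\eta$.
\end{enumerate}
\end{lem}

\pf We argue by induction on $\eta$.

(1) Given a small directed set of pairs $(q,r)$, let $B_\zeta$ be the set of all cofinal branches of $\tau_\zeta$. For each coordinate $j$ which occurs, the union of the nodes $r(j)$ is a cofinal branch of a growing tree or a top node of a non-growing one. Every node lies below some $r(j)$, so Lemma \ref{limit} applies and gives $q^*$. Let $r^*(j)$ be the union just described, and list the remaining top nodes of $q^*$ on unused coordinates of $J$.

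For (2) and (3) we first prove, for all $J$ with $|J|\geq\kp$:

\begin{claim}
Let $r\in V$ be a small partial function on $J$, and let $q\in\Q_\eta$ force that its values lie in $F_\eta$. Then there is $(q',r')\in\D_\eta(J)$ with $q'\leq q$ and $r'\leq r$.
\end{claim}

New coordinates will always be chosen outside $\dom r$. The case $\eta=0$ is trivial. If $\eta$ has cofinality at least $\kp$, then $q$ and $r$ involve only boundedly many stages and the inductive hypothesis applies.

Let $\eta=\zeta+1$. As $\Q_\zeta$ is distributive, we may assume that $q(\zeta)$ is a non-trivial $s\in V$. Any node which $q$ forces into $T_\zeta$ is already in the tree of $s$, since any other node can be excluded by Proposition \ref{step}(1). Let $r^-$ consist of the part of $r$ with values in $F_\zeta$, together with a list, on new coordinates, of the values of the top label of $s$. The Claim at $\zeta$ gives $(\bar q,\bar r)\in\D_\zeta(J)$ below $(q\restr\zeta,r^-)$. Each value of the top label of $s$ now lies below a top node of $\bar q$. So by Proposition \ref{step}(1) we can add a level to $s$ whose label takes only such top nodes as values. Finally extend the values of $r$ in $T_\zeta$ to the new level, and list the rest of that level on new coordinates.

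Now let $\eta$ be a limit of cofinality less than $\kp$, and let $\la\eta_i\ra$ be a small increasing cofinal sequence. We build a descending sequence of pairs $(q_i,r_i)\in\D_{\eta_i}(J)$, with $q_i\leq q\restr\eta_i$ and with $r_i$ below the part of $r$ with values in $F_{\eta_i}$. At step $i$, take a lower bound of the earlier pairs by (1), append the parts of $q$ and $r$ belonging to stages in $[\sup_{i'<i}\eta_{i'},\eta_i)$, and apply the Claim at $\eta_i$. A lower bound of the whole sequence is as required. This proves the Claim.

By the Claim and (1), below any condition we can build a descending sequence in $\D_\eta(J)$ whose first components meet a given small family of dense open subsets of $\Q_\eta$, and then take a lower bound. So $\Q_\eta$ is distributive. In the same way, using Proposition \ref{step}, each $T_\zeta$ is forced to have height $\kp$ and to be normal. By distributivity every member of $\R(J)$ lies in $V$, so the Claim also gives (3). \QED

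\begin{col}\label{stage}
Let $0<\eta<\kp^+$, let $W$ be an extension of $V$ by $\Q_\eta$, and let $J\in V$ have size at least $\kp$.
\begin{enumerate}
\item Any extension of $W$ by $\R(J)$ is an extension of $V$ by an atomless directed closed forcing, which has size $\kp$ if $J$ does.
\item In such an extension, every small subset of the generic filter for $\R(J)$ has a lower bound in the filter. In particular $\R(J)$ is distributive in $W$.
\end{enumerate}
\end{col}

\pf For (1) use $\D_\eta(J)$. For (2), note that $\kp$ stays regular, so we may choose sufficiently high nodes on the relevant generic branches. The resulting small function lies in $W$ by (1). \QED

\begin{col}\label{cc}
$\Q_{\kp^+}$ has a dense subset of size $\kp^+$ and has the $\kp^+$-c.c. It keeps $\kp$ inaccessible and preserves $GCH$. At each stage $\zeta$ it adds a set $X\in[\kp]^\kp$ all of whose finite subsets are permitted by $O_\zeta$.
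\end{col}

\pf The flat conditions are dense. Among any $\kp^+$ of them, the $\Delta$-system lemma gives two which agree on the intersection of their supports, and their union is a common extension. With distributivity this gives the first two sentences. For the last, let $X$ be the set of all marks added at stage $\zeta$ and use Proposition \ref{step}(3). \QED

\subsection{Sealing Branches}

At a limit level we would like to leave out a given branch of the first tree. We must then also leave out branches of later trees, so that no label produces it. The point of the next proof is that it is enough to leave out at most one branch from each tree.

\begin{thm}\label{seal}
$\Q_{\kp^+}$ forces that $T_0$ has no cofinal branch. Thus it forces that $\kp$ is not weakly compact.
\end{thm}

\pf A \emph{place} of a flat condition $q$ is a triple $(\zeta,\sigma,z)$ with $(\sigma,z)$ in the domain of the top label of $q(\zeta)$. Its \emph{value} is the value of that label at $(\sigma,z)$. If $q'\leq q$ is flat, a place $(\zeta,\sigma',z)$ of $q'$ \emph{lies over} $(\zeta,\sigma,z)$ if $\sigma'$ restricts to $\sigma$. We say $q'$ \emph{separates} two places of $q$ if any two places of $q'$ lying over them respectively have incomparable values. This property passes to flat extensions of $q'$.

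\begin{claim}
Given two distinct places of $q$, the flat conditions separating them are dense below $q$.
\end{claim}

Let the places be at stages $\zeta_1\leq\zeta_2$, and let $q'\leq q$ be flat. If the two values are in different trees there is nothing to do. So suppose both are in $T_\xi$; then $\xi<\zeta_1$. The places of $q'$ lying over the two given ones form two disjoint small sets. In the extension by $\Q_{\zeta_1}$ we can choose for each of these places an extension of its value, in such a way that the chosen nodes are pairwise incomparable. This is because making any two coordinates incomparable is a dense open requirement in $\R$, and $\R$ is distributive. Strengthen $q'\restr\zeta_1$ to decide the chosen nodes. By Proposition \ref{step}(1), add a level at stages $\zeta_1$ and $\zeta_2$ with the labels strengthened accordingly. Any flat extension of the result separates the two places. This proves the Claim.

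Now suppose some condition forces that $\dot b$ is a cofinal branch of $T_0$. Below it, using distributivity, choose flat conditions $q_0\geq q_1\geq\cdots$, with $0$ in the support of $q_0$, such that:
\begin{enumerate}
\item $q_{n+1}$ decides which top node of $q_n(0)$ lies on $\dot b$;
\item each top node of $q_n$ has two incomparable extensions in $q_{n+1}$;
\item $q_{n+1}$ separates any two distinct places of $q_n$.
\end{enumerate}
We use the notation of Lemma \ref{limit} for $C=\{q_n:n<\omega\}$. By (2) every stage in the union of the supports is growing. By (1) the decided nodes form a cofinal branch $b_0$ of $\tau_0$.

Two distinct triples $(\zeta,b,z)$ for which $b\cdot z$ is defined restrict to distinct places of $q_n$ for large $n$. So by (3), each branch is of the form $b\cdot z$ for at most one triple. If $b_m$ has been defined and $b_m=b\cdot z$, let $b_{m+1}$ be the first entry of $b$. If $b_m$ is not of this form, stop. The branches $b_0,b_1,\dots$ belong to trees with strictly increasing indices.

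Let $B_\zeta$ consist of all cofinal branches of $\tau_\zeta$ other than the $b_m$. Each node of $\tau_\zeta$ lies on a cofinal branch, since we may extend it successively to the top levels of the $q_n(\zeta)$. By (2) it lies on at least two, and at most one has been removed. So the first hypothesis of Lemma \ref{limit} holds. The second holds because $b\cdot z=b_m$ implies that $b_{m+1}$ is an entry of $b$, so that $b$ is not a tuple from $B_\zeta$.

The resulting lower bound forces both that $b_0$ is an initial segment of $\dot b$ and that $b_0\notin T_0$. This is a contradiction. \QED

\section{Colourings of Pairs}

\subsection{A Rule with Two Colours}

In this subsection $F$ is a forest of size $\kp$. We assume that $\R$ forces $\kp$ to be weakly compact, and that $\R$ has the property in Corollary \ref{stage}(2). So does $\R\times\R$, being isomorphic to $\R$. Fix $\lambda<\kp$ and $c:[\kp]^2\rightarrow\lambda$.

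Apply Fact \ref{unsplit} in the extension to the sets $\{\beta>\alpha:c(\alpha,\beta)=i\}$. This gives $\R$-names $\dot Y_0$ for an unbounded subset of $\kp$ and $\dot f$ for a function from $\kp$ to $\lambda$, such that
$$\Vdash\ \text{for each $\alpha$, }\ c(\alpha,\beta)=\dot f(\alpha)\ \text{ for all sufficiently large }\beta\in\dot Y_0.$$
For $w\in\R$ and $i<\lambda$ let
$$A_{w,i}=\{\beta<\kp:\text{some $w'\leq w$ forces }\dot f(\beta)=i\}.$$
There are only $\kp$ of these sets. So we may also fix a name $\dot Y$ for an unbounded subset of $\dot Y_0$ which is almost contained in, or almost disjoint from, each of them.

\begin{defn}
For $v,w\in\R$ and $i<\lambda$, write $v\rhd_iw$ if $v\Vdash\dot Y\subseteq^*A_{w',i}$ for every $w'\leq w$.
\end{defn}

Informally, any extension of $w$ can accept in colour $i$ the points which $v$ supplies. The relation is preserved when $v$ and $w$ are strengthened.

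\begin{lem}\label{one}
For any $v_0,w_0\in\R$ there are $v\leq v_0$, $w\leq w_0$ and $i<\lambda$ with $v\rhd_iw$.
\end{lem}

\pf Let $g\times h$ be generic for $\R\times\R$ below $(v_0,w_0)$, and let $Y=\dot Y^g$. Suppose that for each $i<\lambda$ there is $w_i\in h$ with $Y\cap A_{w_i,i}$ bounded. Let $w^*$ be a lower bound for the $w_i$. Then
$$\kp=\bigcup_{i<\lambda}A_{w^*,i}\subseteq\bigcup_{i<\lambda}A_{w_i,i}.$$
As $\kp$ is still regular, $Y$ is bounded, a contradiction.

So for some $i$ we have $Y\subseteq^*A_{w',i}$ for all $w'\in h$. Let $(v,w)\leq(v_0,w_0)$ force this. If $w'\leq w$, then $(v,w')$ forces $\dot Y\subseteq^*A_{w',i}$. This statement depends only on the first generic, so $v$ forces it. \QED

\begin{lem}\label{two}
There are $v^*\in\R$ and $i_0,i_1<\lambda$ such that every $v\leq v^*$ has extensions $v_0,v_1$ with $v_0\rhd_{i_0}v_1$ and $v_1\rhd_{i_1}v_0$.
\end{lem}

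\pf For each pair $(i_0,i_1)$, the set of $v$ which have no such extensions is open. Two applications of Lemma \ref{one} show that no $v$ belongs to all of these sets. By distributivity one of them is not dense, and we take $v^*$ with no extension in it. \QED

\begin{lem}\label{pairrule}
There are $K\subseteq\lambda$ with $|K|\leq2$ and a viable rule over $F$ which permits a pair $a$ only if $c(a)\in K$.
\end{lem}

\pf Take $v^*,i_0,i_1$ from Lemma \ref{two}, and let $K=\{i_0,i_1\}$. In a position $(X,\Phi,p)$, write $v_y=p^{\la y\ra}\in\R$ for $y\in\Phi$. The rule makes the following demands and no others:
\begin{enumerate}
\item $v_y\leq v^*$ for each $y\in\Phi$;
\item for distinct $y,y'\in\Phi$ there is $i\in K$ with $v_y\rhd_iv_{y'}$;
\item $v_y\Vdash\dot f(\alpha)\in K$ for each $y\in\Phi$ and $\alpha\in X$;
\item $c``[X]^2\subseteq K$.
\end{enumerate}
These define open sets $O_{\emptyset,1}$, $O_{\emptyset,2}$, $O_{\{\alpha\},1}$ and $O_{\{\alpha,\beta\},0}$ respectively. A single point labelled $v^*$, with no marks, obeys the rule.

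For splitting, label $u_0$ and $u_1$ by the extensions of $v_u$ given by Lemma \ref{two}, and copy the rest of $p$.

For marking, choose for each $y\neq u$ some $i_y\in K$ with $v_u\rhd_{i_y}v_y$. Since $X$ and $\Phi$ are small, $v_u$ forces that all sufficiently large $\beta\in\dot Y$ satisfy
$$\beta\in A_{v_y,i_y}\text{ for all }y\neq u,\qquad c(\alpha,\beta)\in K\text{ for all }\alpha\in X.$$
This property of $\beta$ does not mention the generic, so it holds for arbitrarily large $\beta>\sup X$. For such a $\beta$, strengthen each $v_y$ with $y\neq u$ to force $\dot f(\beta)=i_y$. Demands (1)--(4) then hold for $X\cup\{\beta\}$ and $\Phi\setminus\{u\}$. \QED

\subsection{The Main Result: $\kp\rightarrow[\kp]^2_3$ without Weak Compactness}

\begin{thm}\label{main} $(GCH)$
Let $\kp$ be weakly compact. There is a generic extension in which $GCH$ holds, $\kp$ is inaccessible but not weakly compact, and $\kp\rightarrow[\kp]^2_{\lambda,2}$ for every $\lambda<\kp$. In particular $\kp\rightarrow[\kp]^2_3$ and $\kp\rightarrow[\kp]^2_\kp$.
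\end{thm}

\pf By Fact \ref{silver} we may assume that every atomless closed forcing of size $\kp$ forces $\kp$ to be weakly compact. We define an iteration of rules, using the trivial rule at stage $0$.

At stage $\eta>0$, bookkeeping presents a $\Q_\eta$-name for a colouring $c:[\kp]^2\rightarrow\lambda$ with $\lambda<\kp$. By Corollary \ref{stage}, the assumptions of Section 3.1 hold for $F_\eta$ in the extension by $\Q_\eta$. We let $O_\eta$ be the rule given by Lemma \ref{pairrule}.

By the $\kp^+$-c.c., every colouring in the final model appears at some stage below $\kp^+$. Each such stage has a dense subset of size $\kp$, and $2^\kp=\kp^+$. So the bookkeeping can be arranged to treat every colouring. By Corollary \ref{cc} the final model satisfies $GCH$, $\kp$ is inaccessible there, and each colouring takes at most two values on a set of size $\kp$. By Theorem \ref{seal}, $\kp$ is not weakly compact.

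For the last relation, given a colouring with $\kp$ colours, merge all colours other than $0$ and $1$ and apply $\kp\rightarrow[\kp]^2_3$. \QED

\section{Generalising to All Finite Exponents}

In Lemma \ref{pairrule} each node could accept the new mark independently of the others. For triples, it is each \emph{pair} of nodes which must accept it, and these demands interact. We handle this with a large product and a set of indiscernibles.

Until Theorem \ref{allexp} we assume the following. $F$ is a forest of size $\kp$. For every $J$ with $|J|\geq\kp$, the forcing $\R(J)$ has the property in Corollary \ref{stage}(2) and forces $\kp$ to be measurable. Finally, $D$ is a normal measure on a cardinal $\Lambda>\kp$. Note that $\R(J)$ has the $\kp^+$-c.c.\ by the $\Delta$-system lemma. Fix $\lambda<\kp$ and $c:[\kp]^{<\omega}\rightarrow\lambda$.

\subsection{Limits of Names}

We identify finite subsets of $\Lambda$ with increasing tuples. Call a function on $[\Lambda]^k$ \emph{canonical} if it is injective on $[H]^k$ for some $H\in D$. Call two functions \emph{equivalent} if they have the same $k$ and agree on some such $[H]^k$. We allow $k=0$.

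\begin{fact}\label{canon}\
\begin{enumerate}
\item For every function $h$ on $[\Lambda]^n$ there are $H\in D$, $I\subseteq n$ and a canonical $f$ such that $h(s)=f(\{s(i):i\in I\})$ for all $s\in[H]^n$.
\item Two inequivalent canonical functions have disjoint ranges when restricted to tuples from some $H\in D$.
\end{enumerate}
\end{fact}

Part (1) is the canonical partition theorem of \cite{ER}, in its standard version for normal measures. For (2), use Rowbottom's theorem to make the truth of $f(s)=f'(s')$ depend only on the relative position of $s$ and $s'$. If it held in a position with $s\neq s'$, then moving an element belonging to only one of them would contradict injectivity.

A \emph{$k$-ary name} is a nice $\R[k]$-name for an ordinal below $\lambda$. There are at most $2^\kp$ of these. If $e$ is one, $p\in\R[\Phi]$, and $t$ is a $k$-tuple from $\Phi$, we write $p\Vdash e(t)\in K$ for $p^t\Vdash e\in K$.

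Write $\kp$ as an increasing union of sets $Z_m$ $(m<\omega)$, with $Z_0=\emptyset$ and $|Z_{m+1}\setminus Z_m|=\kp$. A name has \emph{depth $m$} if it mentions only coordinates $(\sigma,z)$ with $z\in Z_m$.

\begin{lem}\label{HL}
Suppose that, successively for each $m<\omega$, we are given a set $\Sigma_m$ of at most $\kp$ sequences $\vec e=\la e_\beta:\beta<\kp\ra$. Each sequence consists of $(k+2)$-ary names of depth $m$, for some $k$ depending on the sequence. Then we can assign to each $\vec e\in\Sigma_m$, before $\Sigma_{m+1}$ is given, a $(k+1)$-ary name $\lim\vec e$ of depth $m+1$, so that the following holds.

Let $\Phi$ be small, let $u\in\Phi$, and let $\Phi'$ result from splitting $u$ into $u_0,u_1$. Well-order $\Phi\setminus\{u\}$, and let $p\in\R[\Phi]$. Suppose that
$$p\Vdash(\lim\vec e\,)(\la u\ra^\frown s)\in K$$
for each of a small set of triples $(\vec e,s,K)$, where $\vec e\in\bigcup_m\Sigma_m$, $s$ is an increasing tuple from $\Phi\setminus\{u\}$, and $K\subseteq\lambda$. Then for arbitrarily large $\beta<\kp$ there is $p'\in\R[\Phi']$ refining $p$ such that, for all of these triples,
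$$p'\Vdash e_\beta(\la u_0,u_1\ra^\frown s)\in K.$$
\end{lem}

\pf Regard $u,u_0,u_1$ as symbols outside $\Lambda$. Put $\Omega=\{u\}\cup\Lambda$ and $\Omega'=\{u_0,u_1\}\cup\Lambda$, and let $\pi:\Omega'\rightarrow\Omega$ be the natural map. Set
$$J=\kp\times(\Omega')^*\times\kp\times\kp,$$
and fix an $\R(J)$-name $\dot U$ for a non-principal $\kp$-complete ultrafilter on $\kp$. We shall construct a map $\nu:\Omega^*\times\kp\rightarrow J$, which tells us where in the product $\R(J)$ to put each coordinate of a label.

\medskip\noindent\emph{The form of $\nu$.} A \emph{pattern of dimension $k$} is a pair $y=(\sigma,z)$, where $z<\kp$ and $\sigma$ is a non-empty tuple from $\{u\}\cup k$ whose range includes $k=\{0,\dots,k-1\}$. For $s\in[\Lambda]^k$, let $\sigma[s]$ be the result of replacing each $i<k$ in $\sigma$ by $s(i)$. Every member of $\Omega^*\times\kp$ is of the form $(\sigma[s],z)$ for exactly one pattern and one $s$.

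We shall choose pairwise inequivalent canonical functions $f_y:[\Lambda]^k\rightarrow J$, one for each pattern $y=(\sigma,z)$, and put $\nu(\sigma[s],z)=f_y(s)$. When $\Sigma_m$ is given, $f_y$ will have been chosen for exactly those patterns with $z\in Z_m$.

\medskip\noindent\emph{Copying up to $\beta$.} Let $g=\la g_j:j\in J\ra$ be generic for $\R(J)$, and let $\beta<\kp$. For $(\sigma,z)\in(\Omega')^*\times\kp$ put
$$g^\beta(\sigma,z)=g_{(\beta,\sigma,z,i)},$$
with $i$ chosen as follows. If $z<\beta$ and $\pi\circ\sigma$ is injective, $i$ is least such that $g_{(\beta,\sigma,z,i)}$ and $g_{\nu(\pi\circ\sigma,z)}$ have the same node on level $\beta$. Such an $i$ exists by genericity. Otherwise $i=0$. For $z\in Z_m$ this definition uses only the $f_y$ already chosen.

If $\Psi\subseteq\Omega'$ is small, then only a small number of coordinates in $\Psi^*\times\kp$ have $z<\beta$. So the function choosing $i$ on $\Psi^*\times\kp$ lies in the ground model. Hence $g^\beta\restr(\Psi^*\times\kp)$ is a subfamily of $g$ selected by a ground model injection, and it is generic for $\R[\Psi]$. The same holds with $Z_m$ in place of $\kp$.

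\medskip\noindent\emph{Step $m$.} Let $\vec e\in\Sigma_m$ consist of $(k+2)$-ary names, and let $s\in[\Lambda]^k$. By the above we can evaluate $e_\beta(\la u_0,u_1\ra^\frown s)$ using $g^\beta$. Let $\chi(\vec e,s)$ be a nice $\R(J)$-name for the value so obtained for $\dot U$-almost all $\beta$.

By the $\kp^+$-c.c.\ there are functions $h_i:[\Lambda]^k\rightarrow J$ $(i<\kp)$ such that $\chi(\vec e,s)$ mentions only the coordinates $h_i(s)$. Apply Fact \ref{canon}(1) to all these functions, for all $\vec e\in\Sigma_m$. This gives at most $\kp$ canonical functions. Now choose $f_y$ for the patterns with $z\in Z_{m+1}\setminus Z_m$ in such a way that each of these canonical functions is equivalent to some old or new $f_y$. This is possible because each dimension has $\kp$ new patterns, and has more than $\kp$ inequivalent canonical functions with which to fill up.

By Fact \ref{canon}(2) and the completeness of $D$, there is $H_m\in D$ such that $\nu$ is injective on $(\{u\}\cup H_m)^*\times Z_{m+1}$. We may also assume that for $s\in[H_m]^k$, the name $\chi(\vec e,s)$ mentions only coordinates in $\nu``\big((\{u\}\cup s)^*\times Z_{m+1}\big)$. Pulling it back along $\nu$ and the tuple $\la u\ra^\frown s$ gives a $(k+1)$-ary name of depth $m+1$. Since $2^\kp<\Lambda$, we can shrink $H_m$ so that for each $\vec e\in\Sigma_m$ this name does not depend on $s$. We call it $\lim\vec e$.

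\medskip\noindent\emph{Verification.} Let $H=\bigcap_mH_m$. Given $\Phi$ and $p$, identify $\Phi\setminus\{u\}$ with a subset of $H$, preserving the order. Then $\nu$ is injective on $\Phi^*\times\kp$, so it carries $p$ to a condition in $\R(J)$. Let $g$ be generic below that condition. By the definition of $\lim\vec e$, we have $\chi(\vec e,s)^g\in K$ for each of the given triples.

As $\dot U^g$ is $\kp$-complete, there are arbitrarily large $\beta$ such that $g^\beta$ gives $e_\beta(\la u_0,u_1\ra^\frown s)$ a value in $K$ for all the triples at once. Take such a $\beta$ above every $z$ occurring in $\dom p$ and above the levels of all values of $p$. Then $p(\pi\circ\sigma,z)$ lies on the branch $g^\beta(\sigma,z)$ whenever it is defined. So the generic filter on $\R[\Phi']$ given by $g^\beta$ contains a condition refining $p$. It therefore contains such a condition $p'$ which also forces all the required statements. \QED

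\subsection{A Rule with Finitely Many Colours in Each Exponent}

We now work backwards from the colouring, undoing one mark or one splitting at a time.

\begin{defn}
A \emph{scheme of type $(j,k)$} is a function $E$ from $[\kp]^j$ to the $k$-ary names. It has the following \emph{derivatives}.
\begin{enumerate}
\item If $j>0$, the \emph{marking derivative}, of type $(j-1,k+1)$, is
$$a\mapsto\lim\la E(a\cup\{\beta\}):\beta<\kp\ra.$$
Here $E(a\cup\{\beta\})$ is regarded as a $(k+2)$-ary name which ignores its first two arguments. For $\beta\in a$ we use the constant $0$ instead.
\item If $k\geq2$, the \emph{splitting derivative}, of type $(j,k-1)$, is
$$a\mapsto\lim\la E(a):\beta<\kp\ra.$$
\end{enumerate}
For $n\geq1$, the only \emph{$n$-scheme} of depth $0$ is $c\restr[\kp]^n$, regarded as a scheme of type $(n,0)$. The $n$-schemes of depth $m+1$ are obtained by taking a derivative of one of depth $m$ and then applying any permutation to the arguments of its names.
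\end{defn}

This recursion runs in parallel with that of Lemma \ref{HL}. We take $\Sigma_m$ to be the set of sequences needed for the derivatives of all $n$-schemes of depth $m$, for all $n$.

Each derivative lowers $2j+k$ by one, so there are only finitely many $n$-schemes. None has type $(0,0)$. Let $t_n$ be the number of sequences of derivatives and permutations leading from type $(n,0)$ to type $(0,1)$. This depends only on $n$. For $n=2$ the types must be $(2,0)$, $(1,1)$, $(0,2)$, $(0,1)$, and the only choice is the permutation at type $(0,2)$. So $t_2=2$.

\begin{lem}\label{genrule}
There are sets $K_n\subseteq\lambda$ with $|K_n|\leq t_n$, and a viable rule over $F$ which permits $a\in[\kp]^n$ $(n\geq1)$ only if $c(a)\in K_n$.
\end{lem}

\pf A scheme of type $(0,1)$ is a single $\R$-name. By distributivity some $v^*\in\R$ decides all the countably many $n$-schemes of this type. Let $K_n$ be the set of values it gives to those for $n$.

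A position $(X,\Phi,p)$ is to obey the rule if
$$p\Vdash E(a)(t)\in K_n$$
for every $n$, every $n$-scheme $E$, of type $(j,k)$ say, every $a\in[X]^j$, and every $k$-tuple $t$ from $\Phi$. These are open demands, as Definition \ref{rule} requires. The schemes of depth $0$ ensure that $a\in[\kp]^n$ is permitted only if $c(a)\in K_n$. A single point labelled $v^*$, with no marks, obeys the rule.

Now let $(X,\Phi,p)$ obey the rule, let $u\in\Phi$, and well-order $\Phi\setminus\{u\}$.

\emph{Splitting.} Any refinement of $p$ meets the demands on tuples which contain at most one of $u_0,u_1$. The $n$-schemes are closed under permutations, so it remains to ensure that
$$p'\Vdash E(a)(\la u_0,u_1\ra^\frown s)\in K_n$$
for increasing $s$. This is a small set of demands. If $E'$ is the splitting derivative of $E$, then $p\Vdash E'(a)(\la u\ra^\frown s)\in K_n$, because $p$ obeys the rule. So Lemma \ref{HL} supplies $p'$.

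\emph{Marking.} For $\beta>\sup X$, the new demands are that
$$p'\Vdash E(a\cup\{\beta\})(s)\in K_n$$
for $a\subseteq X$ and tuples $s$ from $\Phi\setminus\{u\}$. Again we may take $s$ increasing. If $E'$ is the marking derivative of $E$, then $p\Vdash E'(a)(\la u\ra^\frown s)\in K_n$. So Lemma \ref{HL} supplies arbitrarily large $\beta$ together with a label on $\Phi'$, which we restrict to $\Phi\setminus\{u\}$. \QED

\begin{thm}\label{allexp}
If $\kp$ is supercompact and there is a measurable cardinal above $\kp$, then in some generic extension $\kp$ is inaccessible but not weakly compact, and for every $\lambda<\kp$ and $c:[\kp]^{<\omega}\rightarrow\lambda$ there is $X\in[\kp]^\kp$ with $|c``[X]^n|\leq t_n$ for all $n\geq 1$. In particular $\kp$ is Rowbottom, and so J\'onsson.
\end{thm}

\pf Let $\Lambda>\kp$ be measurable. After applying Fact \ref{laver} and then forcing with $Add(\kp^+,1)$, we may assume that $2^\kp=\kp^+$ and that $\kp$ is measurable after any directed closed forcing. These forcings have size less than $\Lambda$, and so does a dense subset of each stage of an iteration of rules. Hence $\Lambda$ stays measurable.

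By Corollary \ref{stage}, the assumptions of this section then hold at each stage $0<\eta<\kp^+$. We proceed as in Theorem \ref{main}, with bookkeeping for colourings of $[\kp]^{<\omega}$ and with Lemma \ref{genrule} in place of Lemma \ref{pairrule}. On the resulting set $X$ the colouring takes only countably many values, so $\kp$ is Rowbottom. \QED

\section{Some Applications: Consistency Strength and Reflection}

The number two in Theorem \ref{main} cannot be lowered, as $\kp\rightarrow[\kp]^2_{2,1}$ is weak compactness. Nor can the large cardinal hypothesis be weakened:

\begin{col}
The following are equiconsistent over $ZFC$.
\begin{enumerate}
\item There is a weakly compact cardinal.
\item There is an inaccessible $\kp$, not weakly compact, with $\kp\rightarrow[\kp]^2_\kp$.
\item $GCH$ holds, and there is an inaccessible $\kp$, not weakly compact, with $\kp\rightarrow[\kp]^2_{\lambda,2}$ for all $\lambda<\kp$.
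\end{enumerate}
\end{col}

\pf Given (1), apply Theorem \ref{main} over $L$ to obtain (3). Clearly (3) implies (2). Given (2), Fact \ref{rinot} shows that (1) holds in $L$. \QED

We finish by returning to the notions of \cite{BW}. There $\kp$ is called \emph{$1$-reflecting} if any two stationary subsets of $\kp$ reflect at a common point. A \emph{$1$-club} is a stationary set containing every $\alpha<\kp$ at which it reflects.

\begin{prop}
In Theorems \ref{main} and \ref{allexp} we may also arrange that for each sequence $\la S_i:i<\kp\ra$ of stationary subsets of $\kp$, there is an inaccessible $\alpha<\kp$ such that $S_i\cap\alpha$ is stationary in $\alpha$ for all $i<\alpha$. Thus $\kp$ is $1$-reflecting and its $1$-club filter is normal.
\end{prop}

\pf Let the bookkeeping also present sequences $\la S_i:i<\kp\ra$ of subsets of $\kp$. Suppose one is presented at stage $\eta>0$, and that some $v\in\R$ forces a club $\dot C$ to avoid some fixed $S_i$. Then use the rule whose only demand is that $v_y\leq v$ for each node $y$, in the notation of Lemma \ref{pairrule}. This is clearly viable. If there is no such $v$, use the trivial rule.

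In the first case, by Proposition \ref{step}(1), for each $\delta<\kp$ there is a level of $T_\eta$ on which the label of every node forces some particular ordinal above $\delta$ into $\dot C$. Let $h(\delta)<\kp$ bound this level and these ordinals. If $\alpha$ is a limit ordinal closed under $h$, the label of any node on level $\alpha$ forces $\alpha\in\dot C$. So $\alpha\notin S_i$, and $S_i$ has become non-stationary.

Hence if all the $S_i$ are stationary in the final model, then they are all stationary after $\Q_\eta*\dot\R$. There $\kp$ is weakly compact, which gives the required $\alpha$. All these models have the same $V_\kp$, so $\alpha$ works in the final model too.

By adding a given club to the front of the sequence, we see that the set of such $\alpha$ is stationary. If the $S_i$ are $1$-clubs, this set is contained in their diagonal intersection. That intersection also contains its reflection points, and so it is a $1$-club. \QED

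\begin{rem}
We do not know whether Theorem \ref{allexp} can hold together with $GCH$, and we make no claim that its hypotheses, or the numbers $t_n$ for $n\geq3$, are optimal. Also, the sets we have produced are only required to be unbounded. Asking for $\gamma$-stationary sets with at most two colours would give a weakening of the $\gamma$-ineffability of \cite{BW}, and we do not know whether for $\gamma\geq1$ this implies weak compactness at an inaccessible cardinal.
\end{rem}

\end{document}
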